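\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\AA{{\mathbb A}} \def\CC{{\mathbb C}} \def\DD{{\mathbb D}}
\def\LL{{\mathbb L}} \def\QQ{{\mathbb Q}} \def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\G{\Gamma} \def\g{\gamma} \def\bb{{bb}} \def\bs{\backslash}
\def\Acal{{\mathcal A}} \def\Bcal{{\mathcal B}} \def\Hcal{{\mathcal H}}
\def\Ical{{\mathcal I}} \def\Lcal{{\mathcal L}} \def\Ocal{{\mathcal O}}
\def\la{\langle} \def\ra{\rangle}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Spin{\operatorname{Spin}}
\newcommand\SO{\operatorname{SO}}
\newcommand\im{\operatorname{Im}}
\newcommand\Fr{\operatorname{Fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
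\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Finite generation of meromorphic automorphic forms]
{Finite generation of algebras of meromorphic automorphic forms of type IV}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An arithmetic arrangement on a type IV domain determines an algebra of
automorphic forms with poles on the arrangement. Looijenga proved that this
algebra is finitely generated under a hypothesis which, for a given group, is
met by only finitely many arrangements. We attach to every chamber at a cusp a
convex cone, its core. We prove that for every arithmetic group in dimension at
least three, and for all but finitely many of its arrangements, the algebra is
finitely generated if and only if the cores are rational. From dimension five
on, this gives finite generation for all but finitely many irreducible
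arrangements.

We also show that the algebra is not always finitely generated. Irrational
cores occur in every dimension from four on, and the finitely many exceptions
occur in every dimension from three on.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\DD$ be a domain of type IV and of dimension $n\ge 3$, and let $\G$ be an
arithmetic group acting on it. A \emph{$\G$-arrangement} is a finite union
$\Hcal$ of $\G$-orbits of rational hyperplane sections of $\DD$; we call it
\emph{irreducible} if it is a single orbit. It defines a hypersurface $D$ in
$X=\G\bs\DD$, with complement $X^\circ$. The meromorphic automorphic forms of
all integral weights that have no poles outside $\Hcal$ form a graded algebra
$A(\Hcal)$. We ask when this algebra is finitely generated.

Looijenga \cite[Corollary 7.5]{L} proved that it is, provided his
compactification of $X^\circ$ has a boundary of codimension $\ge 2$. In the
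formulation of Wang and Williams \cite[\S 2.1]{WW}, the hypothesis is that no
intersection of members of $\Hcal$ is a point of $\DD$, a curve with a cusp, or
a surface with a one-dimensional cusp. Under this hypothesis those authors
found many cases in which $A(\Hcal)$ is a polynomial algebra. The hypothesis
fails for quartic surfaces, and this led Laza and O'Grady \cite{LO} to a refined
program for one tower of arrangements. At the other extreme, $A(\Hcal)$ is
plainly finitely generated if $D$ is the zero set of an automorphic form. We
know of no earlier result for general arrangements, and of no earlier example in
which finite generation fails.

The answer is read off at the cusps. The members of $\Hcal$ through a
zero-dimensional cusp cut a real hyperbolic space into chambers. The stabilizer
of a chamber has a limit set, whose convex hull we call the \emph{core} of the
chamber. We say that the core is \emph{rational} if it is cut out of the chamber
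by finitely many orbits of rational half-spaces. Our main result, Theorem
\ref{thm:main}, says that rationality of all cores is necessary for $A(\Hcal)$
to be finitely generated, and that \emph{for all but finitely many
$\G$-arrangements it is also sufficient}. No assumption is made on $\G$ or on
the way the hyperplanes intersect. For $n=3$ all cores are rational. For
$n\ge 5$ they are rational for all but finitely many irreducible arrangements,
and the same holds for $n=4$ if the quadratic space has Witt index two. In these
cases, then, almost every irreducible arrangement has a finitely generated
algebra. By contrast, Looijenga's hypothesis holds for only finitely many
$\G$-arrangements (Remark \ref{rem:finite}).

One would like to conclude that $A(\Hcal)$ is always finitely generated. This
is false, and none of the above reservations can be dropped. For every quadratic
space with $n\ge 4$ we construct an irreducible arrangement with an irrational
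core (Theorem \ref{thm:irr}). If $n=4$ and the Witt index is one, a single group
can have infinitely many such irreducible arrangements. In every dimension
$n\ge 3$ we also construct an arrangement with rational cores whose algebra is
not finitely generated (Theorem \ref{thm:heegner}). It has normal crossings,
and it violates Looijenga's hypothesis only because it has isolated points of
intersection. The obstruction is a Heegner divisor of infinite order on a
Shimura curve.

Two limitations should be stated. The finite set of arrangements that our
proof leaves aside is not effectively determined, and we have no general
sufficient criterion for its members. That set contains the arrangements to
which Looijenga's theorem applies, so his theorem is not a special case of ours.

Semitoric compactifications and orbit sums of exponentials, which we use
throughout, are taken from \cite{L}. That the normalized classes of Heegner
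divisors tend to the automorphic class is known on the open variety, through
modular forms \cite{BM} or through equidistribution \cite{CU,TT}; their classes
on toroidal compactifications are studied in \cite{BZ,EGT}. What we add to this
is an ampleness statement on a compactification that varies with the divisor.
The congruence argument in Section \ref{sec:irr} is of the kind used in
\cite{BHW}. Section \ref{sec:heegner} follows the pattern of Zariski's example
\cite{Za}, and it uses the Eichler--Shimura relation and gonality in a way that
is familiar from the study of torsion points (compare \cite{Ka,Fr}).

The paper is arranged as follows. Section \ref{sec:boundary} recalls what we
need from \cite{L}. In Section \ref{sec:cores} we solve the problem locally over
the Baily--Borel compactification. In Section \ref{sec:affine} we construct an
affine model of almost every arrangement complement, which makes the local
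answer global. The main theorem and an application to $K3$ surfaces are in
Section \ref{sec:main}. The last two sections contain the counterexamples.

\section*{List of notation}

\begin{itemize}
\item[$V$] A rational quadratic space of signature $(2,n)$, $n\ge 3$, with
inner product $x\cdot y$.
\item[$\Lcal,\lambda$] The automorphic line bundle on the Baily--Borel
compactification $X^\bb$ and its class, also after pull-back.
\item[$\Acal$] The direct image of $\Ocal_{X^\circ}$ on $X^\bb$.
\item[$L,C$] For an isotropic line $I$: the space $I^\perp/I$ and its positive
cone.
\item[$q^\ell$] The function $\exp(2\pi\sqrt{-1}\,\ell\cdot z)$ on the tube
domain.
\item[$\Sigma$] The decomposition of the cones defined by $\Hcal$.
\item[$K_\sigma$] The core of a chamber $\sigma$.
\item[$\bar X,\bar D$] A fixed toroidal compactification and the closure of $D$
in it.
\end{itemize}

\tableofcontents

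\section{The boundary of an arrangement complement}\label{sec:boundary}

\subsection{The algebra and its localization}
Let $\DD$ be a domain attached to $V$ and let $\LL^\times\subset V_\CC$ be the
cone over it. By a \emph{hyperplane} we mean one of the form $v^\perp$ with
$v\in V$, $v^2<0$. An element of weight $k$ of $A(\Hcal)$ is a $\G$-invariant
meromorphic function on $\LL^\times$ that is homogeneous of degree $-k$ and
holomorphic away from $\Hcal$. Since $X^\bb-X$ has codimension $\ge 2$, such
forms are algebraic:
\[
A(\Hcal)=\bigoplus_{k\in\ZZ}H^0(X^\circ,\Lcal^k).
\]
If $\G'\subset\G$ is normal of finite index, the algebra for $\G$ is the ring of
invariants of the one for $\G'$, and the latter is the integral closure of the
former in a finite field extension. So finite generation does not depend on the
group, and in proofs we may take $\G$ to be neat.

The first lemma is standard in the theory of ideal transforms \cite{Na}.

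\begin{lemma}\label{lem:open}
Let $j:W^\circ\subset W$ be a dense open subset of a normal variety and put
$\Bcal=j_*\Ocal_{W^\circ}$. If $\Bcal_p$ is a finitely generated
$\Ocal_p$-algebra, then $\Bcal$ is of finite type near $p$. Whether this is so
depends only on the analytic germ of $(W,W^\circ)$ at $p$.
\end{lemma}
\begin{proof}
After shrinking we have $W=\Spec R$ and a normal, finitely generated
$R$-algebra $R'\subset\Ocal(W^\circ)$ with $R'_p=\Bcal_p$. Let $P$ be a prime
divisor of $\Spec R'$ in the complement of $W^\circ$. Some rational function has
a pole along $P$ and nowhere else. It lies in $R'_p$, so some $g\in R$ with
$g(p)\ne0$ vanishes on $P$. Invert such a $g$ for each of the finitely many
$P$. Then $W^\circ$ has a complement of codimension $\ge2$ in $\Spec R'$, and
$\Bcal$ is the algebra $R'$.

If $\Ical$ is the ideal of $W-W^\circ$, then $\Bcal$ is the union of the duals
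of the ideals $\Ical^m$. Hence $\Bcal_p\otimes\Ocal_p^{an}$ is the ring of
meromorphic germs that are holomorphic on $W^\circ$. Finite generation descends
along a faithfully flat extension, which gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:global}
If $A(\Hcal)$ is finitely generated, then $\Acal$ is of finite type over
$X^\bb$. The converse holds if $X^\circ$ is a dense open subset of an affine
variety $W$ to which the inclusion $X^\circ\to X^\bb$ extends as a morphism.
\end{lemma}
\begin{proof}
Over the affine open set where a holomorphic form $g$ of positive weight is
nonzero, the sections of $\Acal$ are the elements of weight zero of
$A(\Hcal)[g^{-1}]$. This proves the first assertion. For the converse, note that
$W'=\Spec_{X^\bb}\Acal$ is a variety. Restriction of functions defines a
morphism $W'\to W$ of schemes affine over $X^\bb$. So $W'$ is affine, and
$A(\Hcal)$ is the coordinate ring of a $\CC^\times$-bundle over $W'$.
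\end{proof}

\subsection{Chambers}
Let $I\subset V$ be an isotropic line and put $L=I^\perp/I$. We identify $\DD$
with the tube domain $\{z\in L_\CC:\im z\in C\}$. We write $C_+$ for the union
of $C$, the origin and the rational isotropic rays in $\bar C$; these rays
correspond to the isotropic planes $J\supset I$. The translations in $\G$ form a
lattice. Its quotient $T$ of $L_\CC$ is a torus whose characters are the
$q^\ell$, with $\ell$ in the dual lattice $M\subset L$. The image $\bar\G_I$ in
$\mathrm O(L)$ of the stabilizer of $I$ acts on $T$. It permutes the $q^\ell$ up
to roots of unity of bounded order, and so it permutes them exactly for $\ell$
in an invariant sublattice $M_0\subset M$ of finite index.

A member $H\supset I$ of $\Hcal$ defines in $T$ a divisor
$q^{\ell_H}=\zeta_H$, with $\ell_H\in M$ primitive and $\zeta_H$ a root of
unity. Sums over $H$ will always count each such divisor once. The \emph{walls}
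$\ell_H^\perp$ decompose $C_+$ into locally rational cones, and those of maximal
dimension are the \emph{chambers}. Letting $I$ vary, we get the admissible
decomposition $\Sigma$ of \cite[Example 6.4]{L}. Near a point of $C$ we put
$\psi(y)=\frac12\sum|\ell_H\cdot y|$, where the sum is over the nearby walls.
This convex function is well defined up to a linear function.

For a rational isotropic ray with generator $e$, the \emph{height} of $y$ is
$y^2/(e\cdot y)^2$. A \emph{horoball} at $e$ is a set on which the height is
bounded below by a given positive number.

\subsection{Semitoric compactifications}
Let $\Sigma'$ be $\Sigma$ or an admissible refinement of it. We use the
following facts from \cite[\S\S3--7]{L}.

\begin{enumerate}
\item[(a)] There is a normal compactification $X^{\Sigma'}$, proper over
$X^\bb$. It is toroidal if the cones are polyhedral, and refinements define
morphisms. The strata over the cusp of $I$ correspond to the orbits of cones
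$\tau$ that meet $C$. The closure of such a stratum is the image under a finite
map of the complete toric variety defined by the star of $\tau$. Over the
modular curve of an isotropic plane $J$ there is one stratum, a family of
abelian varieties. For $X^\Sigma$ their tangent space is $J^\perp/V_J$, where
$V_J$ is the intersection of $J^\perp$ with the members of $\Hcal$ that contain
$J$.
\item[(b)] The closure $D^{\Sigma'}$ of $D$ is $\QQ$-Cartier and contains no
stratum. The branch defined by $H$ meets the stratum of $\tau$ only if $\tau$
lies in the wall of $H$. Branches through a common point come from hyperplanes
that meet in $\DD$. A linear form defining $H$, viewed as a section of
$\Lcal^{-1}$, is a local equation of its branch.
\end{enumerate}

It follows from (b) that a complete irreducible curve $Y$ that lies in exactly
$\nu$ branches satisfies
\begin{equation}\label{eq:branches}
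D^{\Sigma'}\cdot Y\ge-\nu\,\lambda\cdot Y .
\end{equation}
The difference of the two sides is the intersection number of $Y$ with the other
branches.

Suppose that $\Sigma'$ agrees with $\Sigma$ on a horoball at every rational
isotropic ray. Let $r$ be a continuous $\G$-invariant function on the cones
$C_+$ that is linear and rational on each member of $\Sigma'$ and zero on the
isotropic rays. It defines a $\QQ$-Cartier divisor $B_r$, supported over the
zero-dimensional cusps, whose local equation along the stratum of $\tau$ is
$q^\ell$ with $\ell=r|_\tau$.

\begin{lemma}\label{lem:relample}
If $k>0$ and $k\psi+r$ is strictly convex with respect to $\Sigma'$, then
$kD^{\Sigma'}+B_r$ is ample relative to $X^\bb$. In particular $X^\Sigma$ is
projective and $X^\Sigma-D^\Sigma\to X^\bb$ is an affine morphism.
\end{lemma}
\begin{proof}
It suffices to test ampleness on the components of the fibers. On a toric
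component, the divisor $q^\ell=\zeta$ is linearly equivalent to the toric
divisor of the function $\max(0,-\ell\cdot y)$. So our divisor is given there by
$k\psi+r$, and it is ample. On an abelian fiber it has a Riemann form that is a
positive combination of the squares of the linear forms defined by the
$H\supset J$. This is positive definite on $J^\perp/V_J$. For the last assertion
take $r=0$.
\end{proof}

\section{Finite generation over a cusp}\label{sec:cores}

Let $\sigma\subset C_+$ be a chamber and $\G_\sigma\subset\bar\G_I$ its
stabilizer. The \emph{limit set} of $\G_\sigma$ consists of the isotropic rays
that are limits of rays $\RR_{\ge0}\g y$ with $\g\in\G_\sigma$. It does not
depend on the choice of $y\in C$.

\begin{definition}
The \emph{core} $K_\sigma$ is the closed convex cone spanned by the limit set of
$\G_\sigma$; it is $\{0\}$ if that set is empty. We call it \emph{rational} if
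there is a finite union $O$ of $\G_\sigma$-orbits of rational vectors such that
\[
K_\sigma\cap\sigma=\{y\in\sigma:\ \ell\cdot y\ge0\text{ for all }\ell\in O\}.
\]
\end{definition}

These notions are unchanged when we pass to a subgroup of finite index. If no
member of $\Hcal$ contains $I$, then $\sigma=C_+$ and $K_\sigma=\bar C$ is
rational. If $K_\sigma$ does not meet $C$, then it is rational as well. Indeed,
the neat group $\G_\sigma$ is then trivial or unipotent, and $K_\sigma$ is
$\{0\}$ or a rational isotropic ray. So we can take $O=\{-y_1\}$ for a suitable
invariant rational vector $y_1\in\bar C$.

\begin{theorem}\label{thm:local}
The sheaf of algebras $\Acal$ is of finite type over $X^\bb$ if and only if all
cores are rational.
\end{theorem}

Let $\Bcal$ be the direct image of $\Ocal_X$ on $X^\Sigma$, and let
$p\in X^\Sigma$ be the point that is the stratum of $\sigma$. We first describe
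$R_\sigma=\Bcal_p\otimes\Ocal^{an}_p$.

Choose a smooth toroidal compactification that dominates $X^\Sigma$. Its fan
divides $\sigma$ into regular cones, finite in number modulo $\G_\sigma$. The
letter $\pi$ will denote a maximal one, and $\pi^\vee$ its dual cone. In the
torus embedding of $T$ defined by these cones, let $E$ be the union of the
orbits whose cone meets the interior of $\sigma$. Then $E$ is connected, and
$\G_\sigma\bs E$ is the compact fiber over $p$. So $R_\sigma$ is the ring of
$\G_\sigma$-invariant meromorphic functions near $E$ that are holomorphic on $T$.

Such a function $g$ is defined on a connected neighborhood of $E$ that is
invariant under the compact torus. It therefore has a single expansion
$\sum a_\ell q^\ell$, and its set of exponents is $\G_\sigma$-invariant. In the
chart of $\pi$ this is a Laurent expansion with poles of finite order. By
Dickson's lemma there are finitely many exponents $m_i$ of $g$ such that
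\begin{equation}\label{eq:dickson}
g=\sum_i q^{m_i}h_i,
\end{equation}
where the $h_i$ are power series with exponents in $\pi^\vee$. They converge
near the part of $E$ in this chart, because that part is a union of coordinate
subspaces. For $y\in\sigma$, let $w_y(g)$ be the minimum of $\ell\cdot y$ over
the exponents of $g$. This is a valuation that is nonnegative on
$\Ocal_p^{an}$, and for $y\in\pi$ it equals $\min_i m_i\cdot y$.

Call $\ell\in L$ \emph{bounded below} if the numbers $\g\ell\cdot y$, for
$\g\in\G_\sigma$, are bounded below for some $y\in C$. Every exponent of an
element of $R_\sigma$ has this property.

\begin{lemma}\label{lem:orbitsum}
\begin{enumerate}
\item[(i)] If $\ell$ is bounded below, then $\ell\ge0$ on $K_\sigma$.
\item[(ii)] Conversely, $\ell$ is bounded below if it is positive on
$K_\sigma-\{0\}$, or if it is nonnegative on $K_\sigma$ and $K_\sigma$ meets
$C$.
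\item[(iii)] Let $\ell\in M_0$ be bounded below. Then for every $\pi$ only
finitely many members of $\G_\sigma\ell$ lie outside $\pi^\vee$, and
$S_\ell=\sum_{\ell'\in\G_\sigma\ell}q^{\ell'}$ belongs to $R_\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\g\ell\cdot y=\ell\cdot\g^{-1}y$. The vectors $\g^{-1}y$ tend to
infinity, and their directions accumulate exactly on the limit set. This gives
(i) and the first case of (ii). For the second case take $y\in K_\sigma\cap C$.

For (iii), suppose that distinct vectors $\g_i\ell$ have a limit direction
$\xi'$. We may assume that the $\g_iy$ have a limit direction $\xi$, which lies
in the limit set. The products $(\g_i\ell)^2$ and $\g_i\ell\cdot\g_iy$ are
constant, so $\xi'$ is isotropic and orthogonal to $\xi$. Hence
$\xi'=\pm\xi$, and the sign is positive because $\ell$ is bounded below.
Consequently, for $y$ in a compact subset of $C$, there is a $c>0$ such that
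$\ell'\cdot y\ge c\|\ell'\|$ for almost all $\ell'\in\G_\sigma\ell$. So $S_\ell$
converges normally on $\DD$.

Let $y$ be a generator of $\pi$. If $y\in K_\sigma$, then $\ell'\cdot y\ge0$ for
all $\ell'$ by (i). Otherwise $\xi\cdot y>0$ on the limit set, and
$\ell'\cdot y>0$ for almost all $\ell'$. Thus almost all terms of $S_\ell$
belong to a power series in the chart of $\pi$, which converges absolutely where
$\im z\in C$. A point of $E$ in this chart lies in the orbit of a face that
meets $C$. It therefore lies in an open polydisc whose distinguished boundary
has $\im z\in C$. So the power series is holomorphic there.
\end{proof}

\begin{proposition}\label{prop:point}
The $\Ocal_p$-algebra $\Bcal_p$ is finitely generated if and only if $K_\sigma$
is rational.
\end{proposition}
\begin{proof}
We claim that $K_\sigma\cap\sigma$ is the set of $y\in\sigma$ with $w_y\ge0$ on
$R_\sigma$. One inclusion is Lemma \ref{lem:orbitsum}(i). If $y\notin K_\sigma$,
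choose $\ell\in M_0$ positive on $K_\sigma-\{0\}$ with $\ell\cdot y<0$. Then
$w_y(S_\ell)<0$, and the claim follows.

Suppose that $g_1,\dots,g_t$ generate $\Bcal_p$. Then $K_\sigma\cap\sigma$ is
defined by the inequalities $w_y(g_j)\ge0$. Let $\pi$ run over a system of
representatives of the maximal cones. The orbits of the finitely many exponents
that occur in \eqref{eq:dickson} for the $g_j$ form a set $O$ as in the
definition. So $K_\sigma$ is rational.

Conversely, let $K_\sigma$ be rational, and let $O$ be the union of the orbits
of $\ell_1,\dots,\ell_s\in M_0$. We may assume that the $\ell_i$ are bounded
below. If $K_\sigma$ meets $C$, this follows from Lemma \ref{lem:orbitsum}(ii);
otherwise we take the invariant vector found above. Let $k_0$ bound the number
of members of $O$ outside any $\pi^\vee$. Consider the finitely many functions
$S_{k\ell_i}$ with $1\le k\le k_0$. We show that each $g\in R_\sigma$ has the
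following property.
\begin{quote}
$(*)$ There is a neighborhood $U$ of $p$ such that $g$ is bounded on every subset
of $U\cap X$ on which the $S_{k\ell_i}$ are bounded.
\end{quote}
By compactness it is enough to check this near a point of $E$, in the chart of
some $\pi$. There $S_{k\ell_i}$ is the sum of a bounded function and the $k$th
powers of those $q^{\ell'}$ with $\ell'\in\G_\sigma\ell_i-\pi^\vee$. If the
$S_{k\ell_i}$ are bounded, then so are these $q^{\ell'}$, by Newton's
identities. Now $\pi^\vee$ and $O-\pi^\vee$ span the cone dual to
$K_\sigma\cap\pi$, and this cone contains every exponent of $g$. So the
$q^{m_i}$ in \eqref{eq:dickson} are bounded, which proves $(*)$.

The $S_{k\ell_i}$ are $\Ocal_p^{an}$-linear combinations of finitely many
$g_j\in\Bcal_p$. Over an affine neighborhood of $p$, let $W'$ be the
normalization of the spectrum of the algebra generated by the $g_j$. Suppose
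that $g\in\Bcal_p$ has a pole along a prime divisor $P\subset W'$ whose image
has $p$ in its closure. Then some general point of $P$ lies over $U$. Near that
point the $g_j$ are bounded and $g$ is not, contrary to $(*)$. Hence $\Bcal_p$
is the localization of $\Ocal(W')$ at $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:relample}, $\Acal$ is of finite type if and only if $\Bcal$ is
of finite type outside $D^\Sigma$. The points defined by chambers are not on
$D^\Sigma$. So the condition is necessary by Proposition \ref{prop:point}.

Assume that all cores are rational. The set $Z\subset X^\Sigma$ where $\Bcal$ is
not of finite type is closed by Lemma \ref{lem:open}, and it contains no point
defined by a chamber. Along the stratum of an isotropic plane, the boundary is
either a smooth divisor in a manifold or of codimension $\ge2$. So $Z$ does not
meet such a stratum. Let $\tau$ be a cone that meets $C$. Its stabilizer is
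neat, so it acts trivially on the definite space $\tau^\perp$. It therefore
commutes with the translations by $\tau^\perp\otimes\CC$, and these identify the
germs of $(X^\Sigma,X)$ at all points of the stratum of $\tau$. Hence $Z$ is a
union of such strata. The closure of each of them contains the point of a
chamber, so $Z$ is empty.
\end{proof}

\section{Affine models of arrangement complements}\label{sec:affine}

In this section $\G$ is neat and $\Hcal$ runs through the irreducible
$\G$-arrangements.

\begin{theorem}\label{thm:affine}
For all but finitely many irreducible $\G$-arrangements, $X^\circ$ is a dense
open subset of an affine variety to which the inclusion $X^\circ\to X^\bb$
extends as a morphism.
\end{theorem}

We shall find an ample effective divisor disjoint from $X^\circ$ on a semitoric
compactification. The closure of $D$ will do as far as curves that meet $X$ are
concerned. But it can have degree zero or less on curves over the
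one-dimensional cusps, and so it has to be corrected.

We use the following consequence of Ratner's theory, due to Mozes and Shah
\cite{MS}; see also \cite{CU,EO}.
\begin{quote}
(E) Let the pair $(\mathsf G,\mathsf H)$ be either
$(\SO(2,n)^\circ,\SO(2,n-1)^\circ)$ with $n\ge3$, or
$(\SO(1,n-1)^\circ,\SO(1,n-2)^\circ)$ with $n\ge4$. In an arithmetic quotient of
$\mathsf G$, the invariant probability measures on any sequence of distinct
closed $\mathsf H$-orbits of finite volume converge to the Haar probability
measure.
\end{quote}

\subsection{A fixed compactification}
Let $S\subset X^\bb$ be the modular curve of an isotropic plane $J$. Choose an
isotropic plane $J'$ dual to $J$. The surface defined by $J+J'$ meets the
toroidal boundary over $S$ in a curve $Y_S$, a torsion multisection of the
family of abelian varieties. Each of the finitely many ends of $Y_S$ is given by
a line $I\subset J$. In the tube domain of $I$, our surface is a translate of a
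rational hyperbolic plane in $L$ which contains the primitive generator $e$ of
the ray defined by $J$.

Fix $t>0$ such that the horoballs of height $\ge t$ at distinct rational
isotropic rays are disjoint. There is a constant $c$ with the following
property at every end.
\begin{equation}\label{eq:hull}
\parbox{0.84\textwidth}{If $e\cdot y=e\cdot y'>0$ and the height of $y'$ exceeds
that of $y$ by at least $c$, then $y'$ lies in the convex hull of the set of
vectors $\g y+se$ with $\g\in\bar\G_I$, $\g e=e$, $s\ge0$.}
\end{equation}
Indeed, in suitable coordinates a vector of height $h$ with $e\cdot y=1$ is
$(1,w,\frac12(h+|w|^2))$, and the stabilizer of $e$ translates $w$ over a full
lattice. So it suffices that every $w'$ be a convex combination of lattice
translates of $w$ at distance $\le\sqrt c$ from $w'$.

Now fix a smooth projective toroidal compactification $\bar X$ \cite{AMRT} whose
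boundary $B$ has simple normal crossings. It carries a very ample class
$\eta=\kappa\lambda-B_0$, with $\kappa>0$ and $B_0$ an effective boundary
divisor. By blowing up strata we can arrange two more things. First, every point
over a zero-dimensional cusp lies on a component of $B$ that is contracted to
this cusp. Second, at each end of each $Y_S$ the fan contains a two-dimensional
cone in the hyperbolic plane above, with primitive generators $e$ and $\rho$,
where $\rho$ has height $\ge t+c$.

Put $d=(\bar D\cdot\lambda^{n-1})/\lambda^n$. By $o(d)$ we denote a quantity
whose ratio to $d$ tends to zero as $\Hcal$ runs through the irreducible
arrangements.

\begin{lemma}\label{lem:class}
In $H^2(\bar X,\RR)$ we have $\bar D=d\lambda+o(d)$.
\end{lemma}
\begin{proof}
Since $\kappa\lambda-\eta$ is effective and does not contain $\bar D$, we have
$\bar D\cdot\eta^{n-1}\le\kappa^{n-1}\bar D\cdot\lambda^{n-1}$. So the currents
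$[\bar D]/d$ have bounded mass. Consider the limit of a convergent sequence of
distinct ones. Let $\omega$ be the invariant Chern form of $\Lcal$. By
\cite{Mu}, its extension by zero is a closed current of class $\lambda$, and
$d=\int_D\omega^{n-1}/\int_X\omega^n$. By (E), the limit equals $\omega$ on $X$
(compare \cite[\S2]{TT}). The support theorem for closed positive currents then
shows that its class is $\lambda+\beta$, where $\beta$ is an effective real
divisor supported on $B$.

Suppose that $\beta\ne0$, and let $a\in\{0,1\}$ be the dimension of its image in
$X^\bb$. Put $\theta=\lambda^a\eta^{n-2-a}$. Then
$\lambda\cdot\beta\cdot\theta=0$. The Hodge index theorem on a general surface
whose class is a multiple of $\theta$ gives $\beta^2\cdot\theta<0$. On the other
hand $\bar D\cdot\beta\cdot\theta\ge0$, because $\bar D$ is not a component of
$B$. In the limit this gives $\beta^2\cdot\theta\ge0$, a contradiction.
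\end{proof}

\begin{lemma}\label{lem:interior}
The largest multiplicity $\mu$ of $\bar D$ at a point of $B$ is $o(d)$. With
finitely many arrangements excepted, every irreducible curve
$Y\subset X^\Sigma$ that meets $X$ satisfies
$D^\Sigma\cdot Y\ge\frac12d\,\lambda\cdot Y$.
\end{lemma}
\begin{proof}
A point of $B$ lies on a smooth subvariety $F$ that is contracted to a point of
$X^\bb$ and is not contained in $\bar D$. For $F$ we take either a component of
$B$ or an abelian fiber over a modular curve, so only finitely many classes $F$
occur. The multiplicity at the point is at most
$\bar D\cdot F\cdot\eta^{\dim F-1}$. This is $o(d)$ by Lemma \ref{lem:class},
since $\lambda$ is trivial on $F$.

Pull everything back to a toroidal compactification that dominates $\bar X$ and
$X^\Sigma$. Then $D^\Sigma$ becomes the strict transform of $D$, and
$\bar D-D^\Sigma$ is a boundary divisor. We claim that
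$\bar D-D^\Sigma\le\mu B$. A boundary component is given by a vector
$\sum y_i\rho_i$ in a maximal cone of $\bar X$ with generators $\rho_i$. The
local equation of $\bar D$ at the fixed point of this cone contains a monomial
of degree $\le\mu$. So its order along the component is at most $\mu\sum y_i$,
whereas $\sum y_i$ is the order of $B$. This proves the claim.

If $Y$ meets $X$, then $0<\eta\cdot Y\le\kappa\,\lambda\cdot Y$. So for classes
$\xi$ in a bounded subset of the N\'eron--Severi space of $\bar X$, the ratio
$|\xi\cdot Y|/(\lambda\cdot Y)$ is bounded independently of $Y$. We conclude
that
\[
D^\Sigma\cdot Y\ \ge\ \bar D\cdot Y-\mu\,B\cdot Y\ =\ (d+o(d))\,\lambda\cdot Y
\]
uniformly in $Y$.
\end{proof}

\subsection{The correction at a one-dimensional cusp}
At an end $(I,e,\rho)$ of $Y_S$ we define on $C_+$ the function
\[
\varphi(y)=\sum_{H\supset I,\ H\not\supset J}\max(0,-\ell_H\cdot y),
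\]
with signs chosen such that $\ell_H\cdot e>0$. Only the finitely many walls that
separate $y$ from $e$ contribute. The function $\varphi$ is convex, it is
invariant under the stabilizer of $e$, and $\varphi(y+se)\le\varphi(y)$ for
$s\ge0$. It vanishes on some horoball at $e$, because the walls not containing
$e$ have bounded height.

\begin{lemma}\label{lem:corner}
There is a $\delta>0$ such that, for all but finitely many arrangements, each
$Y_S$ has an end at which $\varphi(y)\ge\delta d\,(e\cdot y)$ for all $y\in C_+$
of height $\le t$.
\end{lemma}
\begin{proof}
We compute the intersection number of $\bar D$ with the closure of $Y_S$. Over
$S$, a branch that meets $Y_S$ contains it. Indeed, it is given by a rational
linear form, and if such a form vanishes at a nonreal point of the projective
line of $J'$, then it vanishes on $J'$.

At an end we use the chart $\CC^2\times(\CC^\times)^{n-2}$ of the cone
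$\la e,\rho\ra$, with coordinates $(t_1,t_2,u)$. The curve is given there by
$t_1=0$ and $u=\text{constant}$. The character $q^{\ell_H}$ is
$t_1^{\ell_H\cdot e}t_2^{\ell_H\cdot\rho}$ times a monomial in $u$. If
$\ell_H\cdot e>0$, the branch of $H$ meets the curve at $t_2=0$ with
multiplicity $\max(0,-\ell_H\cdot\rho)$. If $\ell_H\cdot e=0$ and the branch
passes through the point $t_2=0$ of the curve, then $\ell_H\cdot\rho=0$ and the
branch contains the curve. A branch that contains the curve has its linear form
as a local equation everywhere along it, and so contributes
$-\lambda\cdot Y_S<0$. Therefore
\[
\sum_{\text{ends}}\varphi(\rho)\ \ge\ \bar D\cdot Y_S\ =\ d\,\lambda\cdot Y_S+o(d).
\]
So at some end $\varphi(\rho)\ge\delta d\,(e\cdot\rho)$, with $\delta>0$
independent of $\Hcal$. If $y$ has height $\le t$ and $e\cdot y=e\cdot\rho$,
then $\varphi(y)\ge\varphi(\rho)$ by \eqref{eq:hull}.
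\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Choose a rational number $k$ with $\frac12\delta d\le k\le\delta d$. For each
$S$, take an end as in Lemma \ref{lem:corner} and consider the function
\[
\max\bigl(0,\ k\,(e\cdot y)-\varphi(y)\bigr).
\]
It vanishes outside the horoball of height $\ge t$ at $e$, and it equals
$k\,(e\cdot y)$ on a smaller horoball. Let $r$ be the sum of the distinct
$\G$-translates of these functions; their supports in $C$ are disjoint. Then
$r\ge0$, and $r$ is convex on every chamber. Its domains of linearity define an
admissible refinement $\Sigma'$ of $\Sigma$, which agrees with $\Sigma$ on a
horoball at every rational isotropic ray.

The function $\psi+r$ is locally convex. Indeed, near a point of a chosen
horoball it is the sum of the convex functions $\psi-\varphi$ and
$\max(\varphi,k\,e\cdot y)$. Hence $2\psi+r$ is strictly convex with respect to
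$\Sigma'$. By Lemma \ref{lem:relample} the effective divisor
\[
G=2D^{\Sigma'}+B_r
\]
is ample relative to $X^\bb$. We estimate its degree on an irreducible curve
$Y\subset X^{\Sigma'}$.

If $Y$ is contracted in $X^\bb$, then $G\cdot Y>0=\lambda\cdot Y$. If $Y$ meets
$X$, then $G\cdot Y\ge d\,\lambda\cdot Y$ by Lemma \ref{lem:interior}.

In the remaining case $Y$ maps onto the closure of a modular curve $S$. It lies
in at most $\mu$ branches, so $D^{\Sigma'}\cdot Y\ge-\mu\,\lambda\cdot Y$ by
\eqref{eq:branches}. It is not contained in $B_r$. At the points of $Y$ over the
chosen cusp of $S$, the divisor $B_r$ has the local equation $q^{ke}$, and $q^e$
is a fixed positive rational power of the local parameter of $S$ at that cusp.
So $B_r\cdot Y$ is at least a fixed positive multiple of $k\deg(Y/S)$. This
means that $B_r\cdot Y\ge\delta'd\,\lambda\cdot Y$ with $\delta'>0$ independent
of $\Hcal$ and $Y$. As $\mu=o(d)$, we get
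$G\cdot Y\ge\frac12\delta'd\,\lambda\cdot Y$ for almost all arrangements.

Thus $G-\epsilon\lambda$ is nef for some $\epsilon>0$. Since
$G+\kappa'\lambda$ is ample for large $\kappa'$, it follows that $G$ is ample.
The complement of its support is the affine variety we were looking for.
\end{proof}

\begin{remark}\label{rem:finite}
Under Looijenga's hypothesis every regular function on $X^\circ$ is constant. By
Theorem \ref{thm:affine}, that hypothesis can therefore hold for only finitely
many $\G$-arrangements.
\end{remark}

\section{The algebra of meromorphic automorphic forms}\label{sec:main}

It remains to see that cores are usually rational. We begin with a standard
consequence of strong approximation.

\begin{lemma}\label{lem:frames}
Let $K\subset\Spin(V)(\AA_f)$ be a compact open subgroup. Let $\mathbf u$ and
$\mathbf v$ be bases of negative definite subspaces of $V$ of dimension
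$\le n-1$. If $\mathbf u\in K\mathbf v$, then $\mathbf u=\g\mathbf v$ for some
$\g\in\Spin(V)(\QQ)\cap K$.
\end{lemma}
\begin{proof}
The space $V_1=\mathbf v^\perp$ is indefinite of dimension $\ge3$, so its
rational isometries realize all determinants and spinor norms. By Witt's theorem
we therefore have $\mathbf u=g\mathbf v$ with $g\in\Spin(V)(\QQ)$. Write
$\mathbf u=k\mathbf v$ with $k\in K$. Strong approximation for $\Spin(V_1)$
gives $k^{-1}g=k_1h$ with $k_1\in K$ and $h\in\Spin(V_1)(\QQ)$. Take
$\g=gh^{-1}$.
\end{proof}

\begin{proposition}\label{prop:cross}
Let $n\ge4$ and let $V$ have Witt index two. Then all but finitely many
$\G$-orbits $\Hcal_0$ of hyperplanes have the following property. If an
isotropic line $I$ lies in a member of $\Hcal_0$, then every complete geodesic
in the hyperbolic space of $C$ crosses a wall of $\Hcal_0$ transversally.
\end{proposition}
\begin{proof}
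There are finitely many cusps, so we may fix $I$. All complete geodesics in the
quotient of the hyperbolic space by $\bar\G_I$ meet one compact set. By (E),
all but finitely many $\bar\G_I$-orbits of rational walls are so dense in the
bundle of tangent hyperplanes over that set that they cross every complete
geodesic. So it suffices to find a wall of $\Hcal_0$ whose primitive normal
vector has large norm.

Fix a $\G$-invariant integral lattice $\Lambda\subset V$. We claim that for some
$N$, any two primitive vectors of $\Lambda$ that have the same negative norm and
are congruent modulo $N$ are $\G$-equivalent. The group $\Spin(V)$ has
$\QQ$-rank two and trivial congruence kernel \cite{Ra,PR}. So $\G$ contains the
image of $\Spin(V)(\QQ)\cap K$ for some compact open subgroup $K=\prod K_p$. For
almost all $p$, the group $K_p$ is transitive on the primitive vectors of
$\Lambda_p$ of a given norm, by Eichler's criterion. For the other $p$, note
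that $(g,v)\mapsto(gv,v)$ is a submersion to the manifold of pairs of nonzero
vectors of equal norm. As the set of primitive vectors is compact, any two of
them that have equal norm and are sufficiently close are $K_p$-equivalent. The
claim now follows from Lemma \ref{lem:frames}.

Let $\bar\Lambda\subset L$ be the image of $\Lambda\cap I^\perp$. It contains
isotropic vectors $e,f$ with $b=e\cdot f\ne0$, and we may assume that $2b$
divides $N$. Let $v\in\Lambda\cap I^\perp$ be primitive of norm $-m$ with
$v^\perp\in\Hcal_0$, and let $\bar v$ be its image. For a prime $p$, put
$x_p=\bar v$ if $\bar v\notin N^2\bar\Lambda_p$, and put
\[
x_p=N\Bigl(e-\frac{m}{2bN^2}f\Bigr)
\]
otherwise. In both cases $x_p\in\bar v+N\bar\Lambda_p$, $x_p^2=-m$ and
$x_p\notin pN^2\bar\Lambda_p$. An indefinite affine quadric in at least four
variables has strong approximation \cite[Chapter 9]{Ca}. So there is an
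$x\in\bar v+N\bar\Lambda$ with $x^2=-m$ that is $a$ times a primitive vector,
where $a$ divides $N^2$. Lift $x$ to a vector $v'\in v+N(\Lambda\cap I^\perp)$.
Then $v'$ is primitive, so $v'\in\G v$. Hence $x^\perp$ is a wall of $\Hcal_0$,
and its primitive normal vector has norm $\le-m/N^4$. Only finitely many orbits
$\Hcal_0$ have bounded $m$, so we are done.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\G$ be an arithmetic group acting on a type IV domain of dimension
$n\ge3$.
\begin{enumerate}
\item[(i)] If $A(\Hcal)$ is finitely generated, then all cores of $\Hcal$ are
rational.
\item[(ii)] The converse holds for all but finitely many $\G$-arrangements.
\item[(iii)] If $n=3$, then all cores are rational. So $A(\Hcal)$ is finitely
generated for all but finitely many $\G$-arrangements.
\item[(iv)] Let $n\ge5$, or let $n=4$ and $V$ have Witt index two. Then there
are finitely many $\G$-orbits of hyperplanes such that $A(\Hcal)$ is finitely
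generated for every $\G$-arrangement that contains none of them.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) follows from Lemma \ref{lem:global} and Theorem \ref{thm:local}.

For (ii), pass to a neat subgroup. All but finitely many $\G$-arrangements
contain an orbit of this subgroup to which Theorem \ref{thm:affine} applies. The
affine variety obtained for that orbit also serves for the larger arrangement.
So we conclude by Theorem \ref{thm:local} and Lemma \ref{lem:global}.

For (iii), we may assume that $K_\sigma$ meets $C$. The group $\G_\sigma$ is a
finitely generated Fuchsian group, since it acts on $\sigma$ with a polyhedral
fundamental domain. The convex hull of its limit set is therefore bounded by
finitely many orbits of axes of hyperbolic elements. Such an axis is orthogonal
to the fixed vector of the element, and that vector is rational.

For (iv), note that the Witt index is two when $n\ge5$. Exclude the orbits left
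aside in the proof of (ii) and in Proposition \ref{prop:cross}. If no member of
$\Hcal$ contains $I$, the core at $I$ is $\bar C$. Otherwise no chamber at $I$
contains a complete geodesic, so no core meets $C$. In both cases the cores are
rational.
\end{proof}

\subsection{Application to moduli spaces of $K3$ surfaces}
Let $X_g$ be the moduli space of primitively quasi-polarized $K3$ surfaces of
genus $g$. Here $n=19$, and the irreducible arrangements are the irreducible
Noether--Lefschetz divisors.

\begin{corollary}
For every $g\ge2$, all but finitely many irreducible Noether--Lefschetz divisors
$D\subset X_g$ have the property that
$\bigoplus_{k\in\ZZ}H^0(X_g-D,\Lcal^k)$ is finitely generated. If $g-1$ is
square free, the same is true for all but finitely many finite unions of
Noether--Lefschetz divisors.
\end{corollary}
\begin{proof}
The first assertion is a case of Theorem \ref{thm:main}(iv). If $g-1$ is square
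free, there is only one zero-dimensional cusp \cite{Sc}. Every hyperplane
contains an isotropic line, so every orbit of hyperplanes passes through this
cusp. Hence an arrangement has rational cores as soon as it contains one orbit
to which Proposition \ref{prop:cross} applies. Now use Theorem
\ref{thm:main}(ii).
\end{proof}

\section{An irrational core}\label{sec:irr}

\begin{theorem}\label{thm:irr}
For every $V$ with $n\ge4$ there are an arithmetic group $\G$ and an irreducible
$\G$-arrangement with an irrational core. For this group, infinitely many
arrangements have an algebra that is not finitely generated. If $n=4$ and $V$
has Witt index one, then $\G$ can be chosen such that infinitely many of them
are irreducible.
\end{theorem}
\begin{proof}
Write $V=U\perp L$, where $U$ is a hyperbolic plane, and let $e_I\in U$ generate
an isotropic line $I$. Write $L=L_0\perp L_1$ with $L_0$ of signature $(1,3)$.
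Choose an integral lattice $\Lambda$ compatible with these splittings, such that
$e_I$ is primitive in $\Lambda$ and $\Lambda\cap L_1$ has an orthogonal basis.
Put $\bar\Lambda=\Lambda\cap L$.

A root of unity of degree $\le4$ has order dividing $120$. By Borel's density
theorem there is an integral isometry $\g$ of $L_0$ that preserves the positive
cone and has $\det(\g^{120}-1)\ne0$. By Kronecker's theorem its eigenvalues are
$\alpha^{\pm1}$ and $\exp(\pm\sqrt{-1}\theta)$, with $\alpha>1$ and $\theta/\pi$
irrational. The number $\alpha+\alpha^{-1}$ is irrational, since otherwise
$2\cos\theta$ would be an integer. So the real eigenvectors of $\g$ span a
hyperbolic plane $P$ that is defined over a real quadratic field $\mathbf k$ but
not over $\QQ$. Its conjugate $P'$ is the orthogonal complement of $P$ in
$L_0\otimes\RR$. Let $\Delta$ be the group generated by $\g$ and the sign changes
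of the basis of $L_1$, acting trivially on $U$. For $x\in L\otimes\RR$, we write
$x_P$ for its component in $P$.

We first find $v\in\bar\Lambda$ with $v^2<0$ and $v_P\in C$ such that the only
isotropic rays in $\bar C$ on which all $\delta v$, $\delta\in\Delta$, are
nonnegative are the two rays in $P$. Choose $w$ in the definite space $P^\perp$
with nonzero component in $P'$ and nonzero coordinates in $L_1$. There is a
finite set $\Delta_0\subset\Delta$ such that the convex hull of $\Delta_0w$ is a
neighborhood of $0$ in $P^\perp$. Modulo $\g$ and scalars, the isotropic vectors
$y\in\bar C-P$ lie in a compact set on which $y-y_P\ne0$. On that set
$\min_{\delta\in\Delta_0}\delta w\cdot y$ is negative. This remains true if we
replace $w$ by a nearby rational vector $v$, which we choose with $v_P\in C$.
Finally we clear denominators.

Let $\G$ be generated by $\Delta$ and the principal congruence subgroup $\G(N)$
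of $\Lambda$, and let $\Hcal=\G v^\perp$. We claim that for large $N$ no wall
meets $P\cap C$. A wall is of the form $x^\perp$, where $x\in\bar\Lambda$,
$x^2=v^2$ and $x\equiv\delta v\pmod N$ for some $\delta\in\Delta$. The quadratic
form $Q(x)=x_P^2$ is $\Delta$-invariant. On $\bar\Lambda$ it takes values in
$\mathbf k$, and its conjugate is $x_{P'}^2$. Thus $Q(x)-Q(v)\in N\mathfrak a$
for a fixed lattice $\mathfrak a\subset\mathbf k$. If the wall meets $P\cap C$,
then $Q(x)\le0<Q(v)$. In that case $v^2$ is the sum of three nonpositive terms,
two of which are $Q(x)$ and its conjugate. So $Q(x)-Q(v)$ is a nonzero element
of $N\mathfrak a$ whose two real embeddings are bounded independently of $N$.
This is impossible for large $N$.

So $P\cap C$ lies in the interior of a chamber $\sigma$. All $\delta v$ are
nonnegative on $\sigma$, and $\g$ preserves $\sigma$. Hence the limit set
consists of the two isotropic rays of $P$, and $K_\sigma=P\cap\bar C$. If this
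core were rational, Lemma \ref{lem:orbitsum} would show that its intersection
with every $\pi$ is a rational polyhedral cone. One of these intersections spans
$P$, so $P$ would be defined over $\QQ$. Thus the core is irrational, and
$A(\Hcal)$ is not finitely generated by Theorem \ref{thm:main}(i).

The group $\G$ fixes $e_I$ modulo $N$. If $u\in\Lambda$ has negative norm and
$u\cdot e_I\not\equiv0\pmod N$, then no member of $\G u^\perp$ contains $I$.
Adding such an orbit does not change $\sigma$, and there are infinitely many
such orbits. This proves the second assertion.

Finally, let $n=4$ and let the Witt index be one. Then $L$ is anisotropic over
some $\QQ_p$. So there is a $b\ge0$ such that $x\in\bar\Lambda$ and
$x^2\in p^{2j}\ZZ$ imply $x\in p^{j-b}\bar\Lambda$. Take $N$ prime to $p$, and
consider the primitive vectors $v_j=e_I+p^jv$. They have distinct norms, so they
define distinct orbits of hyperplanes. The walls of $\G v_j^\perp$ include the
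$(\delta v)^\perp$. Each wall is of the form $x^\perp$ with $x^2=v^2$ and
$x\in\delta v+Np^{-b}\bar\Lambda$ for some $\delta\in\Delta$. The argument
above, applied to $p^{-b}\bar\Lambda$, works for all $j$ with one value of $N$.
\end{proof}

\section{An obstruction from Heegner points}\label{sec:heegner}

We now show that the exceptions in Theorem \ref{thm:main}(ii) do occur. Let
$\Lambda=\ZZ^{n+2}$ carry the form $3x_1^2+3x_2^2-y_1^2-\dots-y_n^2$, and let
$v_1,\dots,v_n$ be the basis vectors of norm $-1$. Let $\G=\G(N)$ with
$N=3\cdot2^s$ and $s\ge3$. The hyperplanes $u^\perp$ with $u\in\Lambda$,
$u^2=-1$ and $u\equiv v_i\pmod N$ define a hypersurface $D_i\subset X$. Let
$\Hcal$ be the arrangement defined by $D=D_1+\dots+D_n$.

\begin{theorem}\label{thm:heegner}
The divisor $D$ has simple normal crossings, all cores of $\Hcal$ are rational,
and Looijenga's hypothesis fails only because $Z=D_1\cap\dots\cap D_n$ is
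nonempty. For large $s$, the algebra $A(\Hcal)$ is not finitely generated.
\end{theorem}

Distinct hyperplanes $u^\perp$ and $u'^\perp$ meet in $\DD$ if and only if
$|u\cdot u'|<1$, that is, if and only if $u\cdot u'=0$. This cannot happen if
they belong to the same $D_i$. So $D$ has simple normal crossings, and at most
one branch of $D_i$ passes through any point of $X^\Sigma$. By Witt's theorem, a
curve in which $n-1$ hyperplanes meet is defined by a space isometric to
$V_0=\la3,3,-1\ra$, and a surface in which $n-2$ of them meet is defined by
$V_0\perp\la-1\ra$. The space $V_0$ is anisotropic, so $V_0\perp\la-1\ra$
contains no isotropic plane. Hence the two conditions of Looijenga that concern
cusps are satisfied. This means that $X^\Sigma-X$ has codimension $\ge2$. So
$\Bcal=\Ocal$, and the cores are rational by Proposition \ref{prop:point}. It
also follows that the curves $Y_j=\bigcap_{i\ne j}D_i$ are compact, and that
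$n-1$ branches never meet on the boundary.

\begin{lemma}\label{lem:connected}
Each curve $Y_j$ is connected.
\end{lemma}
\begin{proof}
Let $(u_i)_{i\ne j}$ be orthogonal vectors of norm $-1$ with
$u_i\equiv v_i\pmod N$. By Lemma \ref{lem:frames} it suffices to find, for each
$p$, an element of $\SO(\Lambda_p)$ that is congruent to $1$ modulo $N$, has
trivial spinor norm, and maps every $v_i$ to $u_i$. For $p>3$ this follows from
Witt's theorem for unimodular lattices, since the ternary complement lets us
adjust the determinant and the spinor norm. For $p=2,3$, suppose that
$u\equiv v\pmod N$ have norm $-1$. Compose the reflection in $v$ with the
reflection in $(u+v)/2$. The result maps $v$ to $u$, fixes $\{u,v\}^\perp$, and
is congruent to $1$ modulo $N$. Its spinor norm is congruent to $1$ modulo $24$,
hence a square. Apply this to the indices $i$ one after the other.
\end{proof}

So $Y_j$ is the Shimura curve of $V_0$ of level $N$. The permutations of the
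$v_i$ normalize $\G$, so the number $\epsilon=\#Z/(\lambda\cdot Y_j)$ does not
depend on $j$.

\begin{lemma}\label{lem:torsion}
As $s\to\infty$ we have $\epsilon\to0$. For large $s$, no nonzero multiple of
$Z$ is linearly equivalent on $Y_j$ to a multiple of $\lambda$.
\end{lemma}
\begin{proof}
The curve $Y_j$ is an unramified Galois covering of the curve of level $24$. The
translates of $Z$ under the covering group correspond to the elements of the
orbit of $v_j$ modulo $N$. They are pairwise disjoint and lie over a fixed
finite set. The orbit of $v_j$ under the group of level $24$ is infinite, so the
number of translates tends to infinity. Hence $\epsilon\to0$.

Suppose that the second assertion fails, and let $Z'\ne Z$ be a translate. Then
$P=Z-Z'$ has finite order in the Jacobian. The curve $Y_j$ is a component of the
canonical model over $\QQ$ of the Shimura curve of $\SO(V_0)$ of level $N$, and
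all components are conjugate. This model has good reduction at $5$, and on the
Jacobian of the reduction the Eichler--Shimura relation $T_5=\Fr+5\Fr^{-1}$
holds (see for instance \cite{Ne}). The points of $P$ have complex
multiplication by $\QQ(\sqrt{-1})$. Their conductor is prime to $5$, because a
vector of norm $-1$ splits off from the lattice. So they are defined over a
field unramified at $5$. If $\Fr$ also denotes a Frobenius element, then
\[
R=T_5P-\Fr P-5\Fr^{-1}P
\]
defines a torsion point of the Jacobian over an unramified extension of $\QQ_5$,
and this point reduces to zero. Reduction is injective on such points, so $R$ is
principal.

The divisor $R$ is not zero. Indeed, a point of $P$ has a $T_5$-neighbor whose
conductor is divisible by $5$. That neighbor has only one neighbor of conductor
prime to $5$, so it occurs in $R$ with nonzero coefficient. The positive part of
$R$ has degree at most $12\,\#Z$. So $Y_j$ has gonality at most
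$12\,\#Z=24\epsilon(g-1)$, where $g$ is its genus and we have used
$\lambda\cdot Y_j=2g-2$. But a congruence Shimura curve over $\QQ$ has gonality
at least $\frac{21}{200}(g-1)$, by Abramovich \cite{Ab}. This is a contradiction
when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heegner}]
Only the last assertion remains. Take $s$ so large that $\epsilon<1$ and the
second assertion of Lemma \ref{lem:torsion} holds, and put
$a=1/(n-1-\epsilon)$. For $F\in A(\Hcal)$, let $m_j(F)$ be the order of its pole
along the exceptional divisor of the blowup of $Y_j$, and put
$m(F)=\max_jm_j(F)$. We show that the supremum of $m(F)/k$ over the forms of
weight $k>0$ is $(n-1)a$, and that it is not attained.

The class $\lambda+aD^\Sigma$ has degree $(1-(n-1)a+\epsilon a)\,\lambda\cdot
Y_j=0$ on $Y_j$. Any other curve lies in at most $n-2$ branches. Since
$(n-2)a<1$, inequality \eqref{eq:branches} shows that the class is nef. By Lemma
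\ref{lem:relample} it follows that $\lambda+tD^\Sigma$ is ample for every
rational $t$ with $0<t<a$. A section of a large multiple
$k(\lambda+tD^\Sigma)$ that does not vanish at some point of $Z$ is a form $F$
of weight $k$ with
\begin{equation}\label{eq:lower}
m(F)\ge(n-1)tk.
\end{equation}

Now let $F$ be any nonzero form of weight $k$, and choose $j$ with
$m_j(F)=m(F)=m$. Let $z_i$ be the linear forms that define the hyperplanes
through a lift of $Y_j$. The leading part of $F$ along $Y_j$ is a sum
$\sum f_\beta\prod_{i\ne j}z_i^{-\beta_i}$ over the $\beta$ with
$\sum_{i\ne j}\beta_i=m$. Each $f_\beta$ is a meromorphic form of weight $k-m$
on $Y_j$, with no poles outside $Z$. Choose $f_\beta\ne0$, and let $b\in\ZZ$ be
the largest order of pole that it has at a point of $Z$. At such a point, the
Laurent expansion of $F$ contains a term whose orders of pole are the $\beta_i$
and $b$. Therefore $m\ge m_i(F)\ge m-\beta_i+b$ for all $i\ne j$, and so
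$b\le m/(n-1)$. The divisor $\operatorname{div}f_\beta+bZ$ is effective. Taking
its degree gives
\[
m\ \le\ k+\epsilon b\ \le\ k+\frac{\epsilon m}{n-1},
\qquad\text{that is,}\qquad m\le(n-1)ak .
\]
In case of equality we have $b=ak$ and $\operatorname{div}f_\beta=-akZ$. For
$k\ne0$ this is excluded by Lemma \ref{lem:torsion}.

Suppose that $A(\Hcal)$ is generated by finitely many forms $F_i$ of weights
$k_i$. By what we have just shown, there is a $\delta>0$ such that
$m(F_i)\le(n-1)ak_i-\delta|k_i|$ for all $i$. Each $-m_j$ is a valuation, so
every form $F$ of weight $k>0$ then satisfies $m(F)\le((n-1)a-\delta)k$. This
contradicts \eqref{eq:lower} for $t$ close to $a$.
\end{proof}

\begin{remark}
The proof of Lemma \ref{lem:connected} also shows that each $D_i$ is
irreducible. So $\Hcal$ is an irreducible arrangement for the group generated by
$\G$ and the permutations of the $v_i$. The exceptions in parts (iii) and (iv)
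of Theorem \ref{thm:main} therefore occur as well.
\end{remark}

\begin{problem}
Find an effective bound for the exceptional arrangements in Theorem
\ref{thm:main}. Theorem \ref{thm:heegner} shows that a criterion which covers
them must take Heegner divisors on the curves of the arrangement into account.
We do not know what other obstructions there are.
\end{problem}

\end{document}
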